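\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\newcommand{\Sp}{\mathbb{S}}

\begin{document}
\title[Yamabe metrics on products with a two-sphere]{Optimal Sobolev inequalities and Yamabe metrics on products with a two-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Einstein metrics minimize the Yamabe functional in their conformal classes, but it has not been known which of the other product metrics on $\Sp^2\times\Sp^2$ do so. LeBrun asked whether the product of the round spheres of radii $1$ and $1/\sqrt2$ is a Yamabe metric. We prove that it is. It follows that a product of two round two-spheres is a Yamabe metric if and only if the ratio of the two curvatures lies in $[\frac12,2]$. More generally, let $X$ be a closed Einstein manifold of any dimension with Ricci curvature $t\geq1$. We show that the product of the unit two-sphere with $X$ is a Yamabe metric if and only if $t\leq2$, and that it is then the only one in its conformal class, up to scaling. These results come from a critical Sobolev inequality with two sharp constants on $\Sp^2\times X$, valid whenever the Ricci curvature of $X$ is at least $2$. The proof combines a change of function, which preserves the $L^2$ norm and raises the dimension by two, with a tangent line inequality at a ground state. Together they turn a counterexample into counterexamples of arbitrarily large dimension, which we exclude directly.
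\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

This paper is about product metrics which minimize the Yamabe functional. A minimizer must be stable under small conformal deformations. We ask whether this local condition is also sufficient when one factor is a round two-sphere.

All manifolds are closed and connected, and $\Sp^m$ is the unit sphere in $\mathbb{R}^{m+1}$, with volume $|\Sp^m|$. Unless another measure is displayed, integrals and norms refer to the Riemannian measure \emph{normalized to have total mass one}. Let $(M,g)$ have dimension $n\geq3$ and scalar curvature $R_g$. The metric $g$ is a \emph{Yamabe metric} if it minimizes
\[
\mathcal{E}(g)=\Vol(M,g)^{-\frac{n-2}{n}}\int_M R_g\,dV_g
\]
in its conformal class $[g]$. The minimum is the Yamabe constant $Y(M,[g])$. If $R_g$ is a positive constant, then $g$ is a Yamabe metric exactly when
\begin{equation}\label{eq:yam}
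\|u\|_{\frac{2n}{n-2}}^2\leq\frac{4(n-1)}{(n-2)R_g}\,\|\nabla u\|_2^2+\|u\|_2^2,\qquad u\in H^1(M).
\end{equation}
In that case the Yamabe metrics in $[g]$ are the metrics $u^{4/(n-2)}g$, where $u>0$ gives equality in \eqref{eq:yam}.

\medskip
\subsection{Yamabe metrics on products.}
By a theorem of Obata \cite{Oba71}, an Einstein metric is a Yamabe metric. Except on the round sphere, it is the only one in its conformal class, up to scaling. Beyond the Einstein case it is hard to decide whether a metric of constant positive scalar curvature is minimizing. The classical example where the answer is known is $\Sp^1\times\Sp^{n-1}$, studied by Kobayashi \cite{Kob87} and Schoen \cite{Sch89}. That product is locally conformally flat, while $\Sp^2\times\Sp^2$ is not.

Let $(X,h)$ be an Einstein manifold of dimension $\ell\geq2$ with $\Ric_h=h$. On $\Sp^2\times X$ consider
\begin{equation}\label{eq:ht}
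h_t=g_{\Sp^2}\oplus t^{-1}h,\qquad t>0 .
\end{equation}
The second factor has Ricci curvature $t$, and $h_1$ is Einstein. B\"ohm, Wang and Ziller \cite{BWZ04} showed that $h_t$ is still a Yamabe metric when $t$ is close to $1$. For $t>2$ it is unstable, so it is not a Yamabe metric, see \cite[Section 2]{LeB23}. For other metrics of constant scalar curvature in such conformal classes we refer to \cite{LPZ12,Pet10}.

For $X=\Sp^2$, LeBrun \cite{LeB23} posed the following problem as the ``Technical Question'' of his paper.
\begin{quote}
\emph{Is the metric $h_2$ on $\Sp^2\times\Sp^2$ a Yamabe metric?}
\end{quote}
He had two reasons to single out this metric. It carries a static potential, and its energy $\mathcal{E}(h_2)=12\pi\sqrt2$ equals the Yamabe invariant of $\mathbb{CP}^2$, which he had computed in \cite{LeB97}. He proved that there is a maximal $T\in(1,2]$ such that $h_t$ is the unique Yamabe metric in its class, up to scaling, for $1\leq t<T$. The value of $T$ was left open.

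\medskip
\subsection{$AB$ program.}
The inequality \eqref{eq:yam} belongs to the family
\begin{equation}\label{eq:AB}
\|u\|_{\frac{2n}{n-2}}^2\leq A\|\nabla u\|_2^2+B\|u\|_2^2,\qquad u\in H^1(M),
\end{equation}
whose optimal constants are the subject of the $AB$ program \cite{DH02,Heb99}. With our normalization the smallest admissible $B$ is $1$. One then looks for the smallest $A$ which is admissible together with $B=1$. Functions close to a constant show that
\begin{equation}\label{eq:Alower}
A\geq\frac{4}{(n-2)\lambda_1},
\end{equation}
where $\lambda_1$ is the first positive eigenvalue of $-\Delta$. In the other direction, Ilias \cite{Ili83} proved that $A=\frac{4(n-1)}{n(n-2)}$ is admissible if $\Ric\geq1$. On $\Sp^2\times X$ with $\Ric_X\geq2$, these bounds differ by the factor $\frac{2(n-1)}{n}$. LeBrun's question is equivalent to asking whether the lower bound is the true value for $h_2$.

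\medskip
\subsection{Main results.}
Our first theorem answers the question and determines all Yamabe metrics among the products of two round two-spheres.

\begin{theorem}\label{thm:S2S2}
The metric $h_t=g_{\Sp^2}\oplus t^{-1}g_{\Sp^2}$ on $\Sp^2\times\Sp^2$ is a Yamabe metric if and only if $\frac12\leq t\leq2$. For these $t$, every Yamabe metric in $[h_t]$ is a constant multiple of $h_t$, and
\[
Y(\Sp^2\times\Sp^2,[h_t])=\frac{8\pi(1+t)}{\sqrt t}.
\]
\end{theorem}

In particular, $T=2$. The same threshold holds for every Einstein factor, in every dimension.

\begin{theorem}\label{thm:Einstein}
Let $(X,h)$ have dimension $\ell\geq2$ and satisfy $\Ric_h=h$, and let $t\geq1$. The metric $h_t$ in \eqref{eq:ht} is a Yamabe metric if and only if $t\leq2$. For $1\leq t\leq 2$, every Yamabe metric in $[h_t]$ is a constant multiple of $h_t$.
\end{theorem}

We deduce both theorems from a Sobolev inequality which needs only a lower bound on the Ricci curvature.

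\begin{theorem}\label{thm:Sob}
Let $X$ be a Riemannian manifold of dimension $\ell\geq2$ with $\Ric\geq2$. Then for all $u\in H^1(\Sp^2\times X)$,
\begin{equation}\label{eq:Sob}
\|u\|_{\frac{2(\ell+2)}{\ell}}^2\leq\frac2\ell\,\|\nabla u\|_2^2+\|u\|_2^2 .
\end{equation}
Neither of the constants $\frac2\ell$ and $1$ can be lowered, and equality holds only for constant functions.
\end{theorem}

\begin{remark}
{\rm
Since $n=\ell+2$ and $\lambda_1=2$, Theorem \ref{thm:Sob} says that equality holds in \eqref{eq:Alower}. For functions on $\Sp^2$ alone, \eqref{eq:Sob} is the subcritical inequality of Bidaut-V\'eron and V\'eron \cite{BV91} and Beckner \cite{Bec93}. On the product the exponent is critical. LeBrun also considered the products $\Sp^k\times X$ with $k\geq3$, where the stability threshold is $\frac{k}{k-1}$. We do not treat that case.
}
\end{remark}

\medskip
\subsection{Ideas of the proofs.}
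We first indicate why the known arguments do not reach $t=2$.

\emph{The argument of Obata \cite{Oba71}.} It rests on an integral identity for the conformal factor of a second metric of constant scalar curvature. On a background which is not Einstein, the identity contains the trace-free Ricci tensor. For $t>1$ this tensor is negative along $\Sp^2$, which is the unfavorable sign.

\emph{The argument of B\"ohm, Wang and Ziller \cite{BWZ04} and LeBrun \cite{LeB23}.} It uses compactness of Yamabe metrics to show that uniqueness is an open condition as long as $h_t$ is strictly stable. It cannot prevent a second minimizer from appearing far from $h_t$ at some $t<2$.

\emph{The method of Do, Ganguly, Lam and Lu \cite{DGLL}.} They prove sharp Poincar\'e--Sobolev inequalities for the $p$-Laplacian on hyperbolic space. After rearrangement, they multiply the function by the $p$-th root of a ratio of volume densities. This preserves the $L^p$ norm and moves the problem to Euclidean space, where the Sobolev constant is known. The error is controlled by a tangent line inequality whose point of contact is given by a ground state.

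\emph{Our method.} Our argument resembles the scheme of \cite{DGLL} with $p=2$. For this exponent each of the two ingredients is classical. The difference is that our target space has higher dimension and an unknown Sobolev constant, so we iterate.

Let $u$ be a rearranged minimizer on $\Sp^2\times\Sp^m$ which depends on the second factor. The change of function sends the radial derivative of $u$ to a ground state on $\Sp^2\times\Sp^{m+2}$. The tangent line inequality at this ground state bounds the critical norm of its potential. Hence the Sobolev constant, measured against the Euclidean one, is strictly smaller in the higher dimension (Proposition \ref{prop:key}).

If \eqref{eq:Sob} were false, we could repeat this step until we met a minimizer which depends only on $\Sp^2$. An ordinary differential equation argument shows that such a minimizer has too much energy. So the process would never stop, and this contradicts a lower bound which holds as $m\to\infty$.

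\medskip
The remaining sections have the following content.
\begin{itemize}
\item[Section 2:] We define the model problems and the change of function, and we prove the key inequality.
\item[Section 3:] We estimate the energy of functions which depend only on $\Sp^2$.
\item[Section 4:] We bound the Sobolev constants in large dimensions and prove Theorem \ref{thm:Sob}.
\item[Section 5:] We prove Theorems \ref{thm:S2S2} and \ref{thm:Einstein}.
\end{itemize}

\medskip
\section{The change of function and the key inequality}\label{sec:key}

From now on $\ell\geq2$ is fixed, $m$ ranges over $\ell,\ell+2,\ell+4,\dots$, and
\[
\beta=\frac{2}{\ell-1},\qquad q_m=\frac{2(m+2)}{m},\qquad \Lambda_m=\frac12+\frac\beta4(m-1)^2 .
\]
Then
\begin{equation}\label{eq:Lam}
\Lambda_\ell=\frac\ell2,\qquad\Lambda_{m+2}=\Lambda_m+\beta m .
\end{equation}

\subsection{The model problems.}
Let $M_m=\Sp^2\times\Sp^m$ with the metric $g_{\Sp^2}\oplus\beta^{-1}g_{\Sp^m}$, the Laplacian $\Delta_m$ and the normalized measure $\nu_m$. We write its points as $(x,y)$. Its critical Sobolev exponent is $q_m$. Put
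\[
Q_m(u)=\int\left(|\nabla u|^2+\Lambda_mu^2\right)d\nu_m,\qquad
\mu_m=\inf_{u\not\equiv0}\frac{Q_m(u)}{\|u\|_{q_m}^2}.
\]
The second factor of $M_\ell$ has Ricci curvature $2$, and \eqref{eq:Sob} on $M_\ell$ is the statement $\mu_\ell=\frac\ell2$.

The sharp Euclidean Sobolev constant in dimension $n$ is $S_n=\frac{n(n-2)}{4}|\Sp^n|^{2/n}$. Since $|\Sp^{m+2}|=\frac{2\pi}{m+1}|\Sp^m|$, we have
\begin{equation}\label{eq:K}
K_m:=\frac{S_{m+2}^{(m+2)/2}}{\Vol(M_m)}=\frac{\beta^{m/2}}{2(m+1)}\left(\frac{m(m+2)}{4}\right)^{\frac{m+2}{2}} .
\end{equation}
We compare different dimensions through the ratio
\[
\theta_m=\frac{\mu_m^{(m+2)/2}}{K_m}.
\]
The condition $\theta_m<1$ means that the infimum defining $\mu_m$, taken with the unnormalized measure, is smaller than $S_{m+2}$. By the theorem of Aubin \cite{Aub76}, the infimum is then attained. Moreover, every nonnegative minimizer is smooth and positive, see \cite{Tru68,Heb99}.

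We use rearrangement in the second factor. The following lemma is standard, see \cite{Sun21} for a general treatment.

\begin{lemma}\label{lem:rearr}
Let $X$ have dimension $m$ and $\Ric\geq(m-1)\beta$, and let $u\in H^1(\Sp^2\times X)$. Let $u^\sharp(x,\cdot)$ be the nondecreasing function of $y_{m+1}$ on $\Sp^m$ with the same distribution as $|u(x,\cdot)|$. Then $u^\sharp\in H^1(M_m)$, it has the same distribution as $|u|$, and $\|\nabla u^\sharp\|_2\leq\|\nabla u\|_2$.
\end{lemma}

\begin{proof}
For the derivatives in $y$, apply for each $x$ the P\'olya--Szeg\H{o} inequality which follows from the L\'evy--Gromov isoperimetric inequality \cite{BM82}. For the derivatives in $x$, recall that rearrangement is a contraction in $L^2$. So it does not increase the $L^2$ norms of difference quotients along rotations of $\Sp^2$. Finally, $|\nabla_xu|^2$ is the sum of the squares of the derivatives along the three coordinate rotations.
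\end{proof}

Write $z=y_{m+1}=\cos\rho$. By a \emph{monotone minimizer} for $\mu_m$ we mean a positive minimizer $u=u(x,z)$ which is nondecreasing in $z$ and has $\|u\|_{q_m}=1$. By Lemma \ref{lem:rearr}, one exists whenever $\theta_m<1$. It solves
\begin{equation}\label{eq:EL}
-\Delta_mu+\Lambda_mu=fu,\qquad f:=\mu_mu^{q_m-2}.
\end{equation}
By Whitney's theorem on smooth even functions, $u$ is smooth on $\Sp^2\times[-1,1]$.

\subsection{The change of function.}
A function of $(x,z)$ can be regarded as a function on $M_m$ or on $M_{m+2}$, and the length of its gradient is the same on both. For such functions,
\begin{equation}\label{eq:meas}
\Delta_m=\Delta_x+\beta\left[(1-z^2)\partial_z^2-mz\,\partial_z\right],\qquad
d\nu_{m+2}=\frac{m+1}{m}(1-z^2)\,d\nu_m .
\end{equation}
The radial volume densities of $\Sp^m$ and $\Sp^{m+2}$ are $\sin^{m-1}\rho$ and $\sin^{m+1}\rho$. So the change of function
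\[
g\longmapsto g\left(\frac{\sin^{m-1}\rho}{\sin^{m+1}\rho}\right)^{1/2}=\frac{g}{\sin\rho}
\]
preserves the $L^2$ norm, up to the normalizing factor in \eqref{eq:meas}. We apply it to $g=-\partial_\rho u$.

\begin{lemma}\label{lem:change}
Let $u$ be a monotone minimizer for $\mu_m$ with $\partial_zu\not\equiv0$. Then $v=-\partial_\rho u/\sin\rho=\partial_zu$ is smooth and positive on $M_{m+2}$, and
\begin{equation}\label{eq:v}
-\Delta_{m+2}v+\Lambda_{m+2}v=(q_m-1)fv .
\end{equation}
Moreover, for every smooth function $\varphi$ on $M_{m+2}$,
\begin{equation}\label{eq:pos}
Q_{m+2}(\varphi)\geq(q_m-1)\int f\varphi^2\,d\nu_{m+2}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:meas}, $\partial_z\Delta_m=(\Delta_{m+2}-\beta m)\partial_z$. We differentiate \eqref{eq:EL} in $z$ and use \eqref{eq:Lam} to get \eqref{eq:v}. Since $v\geq0$ and $v\not\equiv0$, the strong maximum principle gives $v>0$.

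The tangent line inequality for $|\cdot|^2$, with point of contact $\varphi\nabla v/v$, reads
\[
|\nabla\varphi|^2\geq\frac{2\varphi}{v}\nabla v\cdot\nabla\varphi-\frac{\varphi^2}{v^2}|\nabla v|^2=\nabla v\cdot\nabla\frac{\varphi^2}{v}.
\]
Integration by parts and \eqref{eq:v} give \eqref{eq:pos}.
\end{proof}

\subsection{The key inequality.}
We now insert a power of $u$ into \eqref{eq:pos}. This device is familiar from the theory of stable solutions \cite{CR75,Far07}.

\begin{proposition}\label{prop:key}
If $\mu_m$ has a monotone minimizer with $\partial_zu\not\equiv0$, then $\theta_{m+2}<\theta_m$.
\end{proposition}

\begin{proof}
Write $q=q_m$, $\omega=1-z^2$ and
\[
I_0=\int\omega u^q\,d\nu_m>0,\qquad I_1=\int\omega fu^q\,d\nu_m .
\]
By \eqref{eq:meas}, $\Delta_m\omega=2\beta\,(m-(m+1)\omega)$. We multiply \eqref{eq:EL} by $\omega u^{q-1}$ and integrate. Since $\int u^q\,d\nu_m=1$ and $\frac2q=\frac{m}{m+2}$, we obtain
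\[
(q-1)\int\omega u^{q-2}|\nabla u|^2\,d\nu_m=I_1-\Lambda_mI_0+\frac{\beta m}{m+2}\bigl(m-(m+1)I_0\bigr).
\]
On the other hand, \eqref{eq:pos} with $\varphi=u^{q/2}$ gives, by \eqref{eq:meas},
\[
\frac{q^2}{4}\int\omega u^{q-2}|\nabla u|^2\,d\nu_m+(\Lambda_m+\beta m)I_0\geq(q-1)I_1 .
\]
Here $q-1=\frac{m+4}{m}$ and $\frac{q^2}{4(q-1)}=\frac{(m+2)^2}{m(m+4)}$. We eliminate the gradient term and multiply by $m(m+4)$. The result is
\[
4(m+3)I_1+\bigl(4\Lambda_m-\beta m(m-2)\bigr)I_0\leq\beta m^2(m+2).
\]
The coefficient of $I_0$ equals $2+\beta$, which is positive. Therefore
\begin{equation}\label{eq:I1}
I_1<\frac{\beta m^2(m+2)}{4(m+3)} .
\end{equation}

Next, \eqref{eq:v} and the H\"older inequality on $M_{m+2}$ give
\[
\mu_{m+2}\|v\|_{q_{m+2}}^2\leq Q_{m+2}(v)=(q-1)\int fv^2\,d\nu_{m+2}\leq(q-1)\|f\|_{\frac{m+4}{2}}\|v\|_{q_{m+2}}^2 .
\]
Since $f^{(m+2)/2}=\mu_m^{(m+2)/2}u^q$, we have $\int f^{(m+4)/2}d\nu_{m+2}=\frac{m+1}{m}\mu_m^{(m+2)/2}I_1$. So by \eqref{eq:I1},
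\[
\frac{\mu_{m+2}^{(m+4)/2}}{\mu_m^{(m+2)/2}}\leq\left(\frac{m+4}{m}\right)^{\frac{m+4}{2}}\frac{m+1}{m}\,I_1
<\beta\,\frac{m+1}{m+3}\cdot\frac{(m+2)(m+4)}{4}\left(\frac{m+4}{m}\right)^{\frac{m+2}{2}} .
\]
By \eqref{eq:K}, the last expression is exactly $K_{m+2}/K_m$.
\end{proof}

\medskip
\section{The problem on the two-sphere}\label{sec:S2}

In this section $q=q_m$, so that $2<q\leq4$. For $\Lambda>0$ let
\[
\kappa_m(\Lambda)=\inf\left\{\|\nabla u\|_2^2+\Lambda\|u\|_2^2:\ u\in H^1(\Sp^2),\ \|u\|_q=1\right\}.
\]
This problem is subcritical. By compactness and rearrangement, it has a positive minimizer which is a smooth nondecreasing function of $s=x_3\in[-1,1]$. We fix such a minimizer $u$. The measure of $\Sp^2$ becomes $\frac12ds$, we have $|\nabla u|^2=(1-s^2)u'^2$, and
\begin{equation}\label{eq:ODE}
\Delta u=\bigl((1-s^2)u'\bigr)'=(\Lambda-f)u,\qquad f:=\kappa_m(\Lambda)u^{q-2}.
\end{equation}
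We write
\[
\tau=\frac{\|\nabla u\|_2^2}{\|u\|_2^2},\qquad\xi=\frac{2\Lambda}{m}-1,\qquad\sigma=\frac{m}{2(m+1)} .
\]
As an infimum of affine functions, $\kappa_m$ is concave, hence locally Lipschitz. The affine function defined by $u$ touches it from above at $\Lambda$. So wherever $\kappa_m$ is differentiable,
\begin{equation}\label{eq:deriv}
\frac{\kappa_m'(\Lambda)}{\kappa_m(\Lambda)}=\frac{1}{\Lambda+\tau}.
\end{equation}
Thus upper bounds for $\tau$ give lower bounds for $\kappa_m$.

\subsection{Two bounds for $\tau$.}
The first bound is useful for small $\xi$. It is the Bochner argument of \cite{BE85,BV91} with the remainder kept, as in \cite{DEKL14}.

\begin{lemma}\label{lem:bochner}
If $u$ is not constant, then $\tau\leq\frac{32}{7}\xi$. In particular, if $\Lambda\leq\frac m2$, then every positive minimizer is constant and $\kappa_m(\Lambda)=\Lambda$.
\end{lemma}

\begin{proof}
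The proof does not use the symmetry of $u$. Let $P=|\nabla u|^2/u$ and $D=\|\nabla u\|_2^2$. From \eqref{eq:ODE} we get
\[
\int(\Delta u)^2=(q-1)\int f|\nabla u|^2-\Lambda D,\qquad\int f|\nabla u|^2=\Lambda D-\int P\Delta u .
\]
Hence
\[
\int(\Delta u)^2+(q-1)\int P\Delta u=(q-2)\Lambda D=2(1+\xi)D .
\]
Let $E$ and $F$ be the trace-free parts of $\nabla^2u$ and of $u^{-1}du\otimes du$. The Bochner formula and the identity $\int\operatorname{div}(P\nabla u)=0$ give
\[
2\int|E|^2=\int(\Delta u)^2-2D,\qquad2\int\langle E,F\rangle=\int P^2-2\int P\Delta u,
\]
and $2|F|^2=P^2$. With $b=\frac{q-1}{4}\in(\frac14,\frac34]$ we conclude that
\[
0\leq2\int|E-bF|^2=2\xi D-b(2-b)\int P^2 .
\]
Now $b(2-b)\geq\frac7{16}$, and $\int P^2\geq D^2/\|u\|_2^2=\tau D$ by the Cauchy--Schwarz inequality. If $D>0$, it follows that $\frac7{16}\tau\leq2\xi$.
\end{proof}

The second bound has the correct growth for large $\xi$. It relies on the following monotonicity.

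\begin{lemma}\label{lem:eta}
The function $\eta(s)=su'(s)/u(s)$ is nondecreasing on $[0,1]$.
\end{lemma}

\begin{proof}
By \eqref{eq:ODE}, $w=u'/u$ satisfies $(1-s^2)(w'+w^2)-2sw=\Lambda-f$. Since $f'=\frac4mfw$, differentiation gives
\[
(1-s^2)w''+\bigl[2(1-s^2)w-4s\bigr]w'=w\Bigl(2sw+2-\frac4mf\Bigr).
\]
We substitute $w=\eta/s$. With $p(s)=(1-s^2)^2u^2/s^2$, the equation becomes
\begin{equation}\label{eq:eta}
(p\eta')'=\frac{2(1-s^2)u^2}{s^4}\,\eta\,\Bigl(\eta-1-\frac2ms^2f\Bigr),\qquad0<s<1 .
\end{equation}
Suppose that $(s_1,s_2)$ is a component of $\{s\in(0,1):\eta'(s)<0\}$. Since $\eta(0)=0$ and $\eta\geq0$ on $[0,1]$, we have $s_1>0$, and $\eta>0$ on $(s_1,s_2)$. The function $p\eta'$ is negative on this interval and vanishes at both ends. (If $s_2=1$, use $p(1)=0$.) So $(p\eta')'$ is negative at some point of the interval and positive at a later one. But the last factor in \eqref{eq:eta} is decreasing there, because $f$ is positive and nondecreasing. This is a contradiction.
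\end{proof}

\begin{lemma}\label{lem:virial}
If $\xi\geq0$, then $\tau\leq\xi+\sigma$.
\end{lemma}

\begin{proof}
Let
\[
H=(1-s^2)u'^2+\frac2qfu^2-(\Lambda+\xi)u^2 .
\]
By \eqref{eq:ODE},
\begin{equation}\label{eq:Hprime}
H'=2u'(su'-\xi u)=2uu'(\eta-\xi).
\end{equation}

\emph{Step 1: an identity of Kazdan--Warner type.} Let $d_1=\int s|\nabla u|^2$ and $d_0=\int su^2=\int(1-s^2)uu'$. Integration by parts and \eqref{eq:Hprime} give
\[
\int sH=\frac12\int(1-s^2)H'=d_1-\xi d_0 .
\]
Multiplying \eqref{eq:ODE} by $su$ and integrating gives $\int sfu^2=d_1+(\Lambda+1)d_0$. Since $\frac2q(\Lambda+1)-\Lambda=-\frac2q\xi$, the definition of $H$ yields
\[
\int sH=\Bigl(1+\frac2q\Bigr)(d_1-\xi d_0).
\]
The two formulas together show that $\int sH=0$.

\emph{Step 2: the sign of $H$.} At $s=-1$, \eqref{eq:ODE} reads $2u'=(\Lambda-f)u$. So $f(-1)\leq\Lambda$, and $H(-1)<0$. On $[-1,0]$ we have $\eta\leq0\leq\xi$. Hence $H$ is nonincreasing, and so negative, on $[-1,0]$. By Lemma \ref{lem:eta} and \eqref{eq:Hprime}, on $[0,1]$ it is first nonincreasing and then nondecreasing, where either part may be empty. Thus there is $s_0\in(0,1]$ with $(s_0-s)H(s)\leq0$ for all $s\in[-1,1]$.

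\emph{Step 3: conclusion.} By the first two steps, $s_0\int H=\int(s_0-s)H\leq0$. Since $\int fu^2=(\tau+\Lambda)\|u\|_2^2$, this means
\[
\tau+\frac{m}{m+2}(\tau+\Lambda)\leq\Lambda+\xi .
\]
With $\Lambda=\frac m2(1+\xi)$, this is $\tau\leq\xi+\sigma$.
\end{proof}

\subsection{The function $\kappa_m$.}

\begin{proposition}\label{prop:kappa}
Let $\Lambda\geq\frac m2$ and $\zeta=\frac{m+1}{m}\left(\frac{2\Lambda}{m}-1\right)$. Then
\[
\kappa_m(\Lambda)^{\frac{m+2}{2}}\geq\Bigl(\frac m2\Bigr)^{\frac{m+2}{2}}(1+\zeta)^{\frac m2}\exp\Bigl(\frac{4}{125}\cdot\frac{m}{m+2}\min\{1,7\zeta\}\Bigr).
\]
\end{proposition}

\begin{proof}
We have $\xi=2\sigma\zeta$, $\frac{d\Lambda}{d\zeta}=m\sigma$ and $\Lambda+\xi+\sigma=(m+2)\sigma(1+\zeta)$. Let $\gamma(\zeta)=\left(\frac12-\frac{25}{7}\zeta\right)_+$. Lemmas \ref{lem:bochner} and \ref{lem:virial} give
\[
\tau\leq\min\Bigl\{\xi+\sigma,\frac{32}{7}\xi\Bigr\}=\xi+\sigma-2\sigma\gamma(\zeta).
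\]
So by \eqref{eq:deriv}, for almost every $\zeta>0$,
\[
\frac{d}{d\zeta}\ln\kappa_m^{\frac{m+2}{2}}\geq\frac{m(m+2)}{2\,[(m+2)(1+\zeta)-2\gamma(\zeta)]}\geq\frac{m}{2(1+\zeta)}+\frac{m}{m+2}\cdot\frac{\gamma(\zeta)}{(1+\zeta)^2}.
\]
The function $J(\zeta)=\int_0^\zeta\gamma(r)(1+r)^{-2}dr$ is concave and nondecreasing, and
\[
J\Bigl(\frac17\Bigr)=J\Bigl(\frac7{50}\Bigr)=\frac12-\frac{25}{7}\ln\frac{57}{50}=0.03204\ldots>\frac{4}{125}.
\]
Hence $J(\zeta)\geq\frac{4}{125}\min\{1,7\zeta\}$. It remains to integrate from $\zeta=0$, where $\kappa_m=\frac m2$.
\end{proof}

\subsection{Comparison of the constants.}
For integers $j\geq2$ let
\[
a_j=\frac{4(j+1)}{j+2}\left(\frac{j-1}{j+2}\right)^{j/2}.
\]
Then $a_2=\frac34$, $a_4=\frac56$ and $a_j\to4e^{-3/2}$ as $j\to\infty$. By \eqref{eq:K},
\begin{equation}\label{eq:aK}
\frac{(m/2)^{(m+2)/2}}{K_m}=a_m\left(\frac{\ell-1}{m-1}\right)^{m/2}.
\end{equation}
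In particular, the identity $\mu_\ell=\frac\ell2$ which we want to prove is the same as $\theta_\ell=a_\ell$. With $i=j+3$, the power series of the logarithm gives
\begin{equation}\label{eq:ainc}
\begin{aligned}
\ln\frac{a_{j+2}}{a_j}&=\frac j2\ln\frac{j+1}{j-1}-\frac i2\ln\frac{i+1}{i-1}-\frac12\ln\Bigl(1-\frac1{i^2}\Bigr)\\
&=\sum_{k\geq1}\left(\frac{j^{-2k}}{2k+1}+\frac{i^{-2k}}{2k(2k+1)}\right)>\frac1{3j^2}+\frac1{6(j+3)^2}.
\end{aligned}
\end{equation}
Therefore
\begin{equation}\label{eq:alim}
a_\ell<a_{\ell+2}<\dots<4e^{-3/2}<1 .
\end{equation}

\begin{proposition}\label{prop:sym}
For all $m\in\{\ell,\ell+2,\dots\}$ we have $\kappa_m(\Lambda_m)^{(m+2)/2}\geq a_\ell K_m$.
\end{proposition}

\begin{proof}
For $\Lambda=\Lambda_m$, the parameter in Proposition \ref{prop:kappa} is
\[
\zeta=\frac{(m^2-1)(m-\ell)}{m^2(\ell-1)}\geq0 .
\]
Thus $1+\zeta=\frac{m-1}{\ell-1}(1-\varepsilon)$ with $\varepsilon=\frac{m-\ell}{m^2(m-1)}$. By Proposition \ref{prop:kappa} and \eqref{eq:aK}, it is enough to show that
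\begin{equation}\label{eq:delta}
\delta:=\ln\frac{a_\ell}{a_m(1-\varepsilon)^{m/2}}\leq\frac{4}{125}\cdot\frac{m}{m+2}\min\{1,7\zeta\}.
\end{equation}
For $m=\ell$ both sides vanish, so let $m\geq\ell+2$.

\emph{The case $\ell=2$.} Here $m\geq4$ and $a_m\geq\frac56$. By the Bernoulli inequality,
\[
(1-\varepsilon)^{m/2}\geq1-\frac{m-2}{2m(m-1)}\geq\frac{11}{12}.
\]
Since $\frac56\cdot\frac{11}{12}>\frac34=a_2$, we get $\delta<0$.

\emph{The case $\ell\geq3$.} For $j\geq3$ we have $j^2(j^2-1)\geq8j^2\geq2(j+3)^2$. So the last expression in \eqref{eq:ainc} is at least $\frac{1}{3(j^2-1)}=\frac16\bigl(\frac1{j-1}-\frac1{j+1}\bigr)$. Let $r=\frac{\ell-1}{m-1}$. Summing over $j=\ell,\ell+2,\dots,m-2$, and using $\varepsilon\leq\frac1m$, we get
\[
\ln\frac{a_m}{a_\ell}\geq\frac{1-r}{6(\ell-1)},\qquad
-\frac m2\ln(1-\varepsilon)\leq\frac{m\varepsilon}{2(1-\varepsilon)}\leq\frac{1-r}{2(m-1)}=\frac{r(1-r)}{2(\ell-1)} .
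\]
Hence
\[
\delta\leq\frac{(1-r)(3r-1)}{6(\ell-1)} .
\]
The numerator is at most $\frac13$, so $\delta\leq\frac1{54}$ if $\ell\geq4$. If $\ell=3$, then $r\leq\frac12$, the numerator is at most $\frac14$, and $\delta\leq\frac1{48}$.

Since $m\geq5$, we also have $\delta\leq\frac{1-r}{2(m-1)}\leq\frac{1-r}{8}$. Moreover $\zeta=(1-m^{-2})\frac{1-r}{r}\geq1-r$, because $r\leq\frac{m-3}{m-1}\leq1-m^{-2}$. Altogether,
\[
\delta\leq\min\Bigl\{\frac1{48},\frac\zeta8\Bigr\}\leq\frac1{48}\min\{1,7\zeta\}.
\]
This proves \eqref{eq:delta}, since $\frac{4}{125}\cdot\frac{m}{m+2}\geq\frac{4}{175}>\frac1{48}$.
\end{proof}

\medskip
\section{The sharp Sobolev inequality -- Proof of Theorem \ref{thm:Sob}}\label{sec:proof}

\subsection{Large dimensions.}
We combine the inequality on $\Sp^2$ with the sharp Sobolev inequality on $\Sp^m$, one factor at a time. Slicing arguments of this kind were used in \cite{ADH13,DEL12}. The argument loses a constant, but the loss disappears as $m\to\infty$.

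\begin{proposition}\label{prop:large}
We have $\liminf_{m\to\infty}\theta_m\geq4e^{-3/2}$.
\end{proposition}

\begin{proof}
Let $m\geq\ell+2$ and $c_m=\frac m2\left(\frac{m+1}{m}\right)^{m/2}$. We claim that
\begin{equation}\label{eq:keller}
\kappa_m(1+\lambda)^{\frac{m+2}{2}}\geq c_m\lambda^{m/2},\qquad\lambda>0 .
\end{equation}
If $1+\lambda\geq\frac m2$, this follows from Proposition \ref{prop:kappa}, because
\[
\frac m2(1+\zeta)=\frac{m+1}{m}(1+\lambda)-\frac12\geq\frac{m+1}{m}\lambda .
\]
Otherwise $\kappa_m(1+\lambda)=1+\lambda$ by Lemma \ref{lem:bochner}, and the weighted arithmetic-geometric mean inequality gives
\[
(1+\lambda)^{\frac{m+2}{2}}\geq\frac{m+2}{2}\left(\frac{m+2}{m}\lambda\right)^{m/2}\geq c_m\lambda^{m/2}.
\]

It suffices to test $\mu_m$ with smooth positive functions $u$ such that $\|u\|_q=1$, where $q=q_m$. For $y\in\Sp^m$, let $W(y)$ and $U(y)$ be the $L^2$ and $L^q$ norms of $u(\cdot,y)$ on $\Sp^2$. Put
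\[
L=\Lambda_m-1=\frac\beta4\left((m-1)^2-\ell+1\right),\qquad\lambda(y)=L\,U(y)^{2q/m}.
\]
Then $0<L\le\frac\beta4m(m-2)$ and $\|\lambda\|_{m/2}=L$. The sharp Sobolev inequality on the unit sphere $\Sp^m$ \cite{Aub76} states that
\[
\|\nabla W\|_2^2\geq\frac{m(m-2)}{4}\Bigl(\|W\|_{\frac{2m}{m-2}}^2-\|W\|_2^2\Bigr).
\]
The bracket is nonnegative. So, with the H\"older inequality,
\[
\beta\|\nabla W\|_2^2+L\|W\|_2^2\geq L\|W\|_{\frac{2m}{m-2}}^2\geq\int_{\Sp^m}\lambda W^2 .
\]
By the Cauchy--Schwarz inequality, $|\nabla W|^2\leq\int_{\Sp^2}|\nabla_yu|^2$, with gradients taken on the unit sphere. Using \eqref{eq:keller} and $\frac{2q}{m+2}=q-2$, we obtain
\[
Q_m(u)\geq\int_{\Sp^m}\int_{\Sp^2}\left(|\nabla_xu|^2+(1+\lambda)u^2\right)\geq\int_{\Sp^m}\kappa_m(1+\lambda)\,U^2\geq\bigl(c_mL^{m/2}\bigr)^{\frac2{m+2}}\int_{\Sp^m}U^q .
\]
The last integral equals $1$. Hence, by \eqref{eq:K},
\[
\theta_m\geq\frac{c_mL^{m/2}}{K_m}=\frac{4(m+1)}{m+2}\left(\frac{(m+1)\left((m-1)^2-\ell+1\right)}{m^2(m+2)}\right)^{m/2}.
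\]
The expression in the large parentheses is $1-\frac3m+O(m^{-2})$, and the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:Sob}.}
\emph{The model problems.} We claim that
\begin{equation}\label{eq:claim}
\theta_m\geq a_\ell\qquad\text{for all }m\in\{\ell,\ell+2,\dots\}.
\end{equation}
Suppose not. By Proposition \ref{prop:large} and \eqref{eq:alim}, there is a largest $m$ with $\theta_m<a_\ell$. Since $a_\ell<1$, there is a monotone minimizer $u$ for $\mu_m$. If $\partial_zu\equiv0$, then $\mu_m\geq\kappa_m(\Lambda_m)$, and Proposition \ref{prop:sym} gives $\theta_m\geq a_\ell$. If $\partial_zu\not\equiv0$, then Proposition \ref{prop:key} gives $\theta_{m+2}<\theta_m<a_\ell$. Both conclusions contradict the choice of $m$. This proves \eqref{eq:claim}.

For $m=\ell$, \eqref{eq:claim} and \eqref{eq:aK} give $\mu_\ell\geq\frac\ell2$. The constant function gives the reverse inequality. So $\mu_\ell=\frac\ell2$ and $\theta_\ell=a_\ell$.

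\emph{General $X$.} Let $X$ be as in the theorem and $u\in H^1(\Sp^2\times X)$. Since $(\ell-1)\beta=2$, Lemma \ref{lem:rearr} applies with $m=\ell$. It gives
\[
\|\nabla u\|_2^2+\frac\ell2\|u\|_2^2\geq Q_\ell(u^\sharp)\geq\frac\ell2\|u^\sharp\|_{q_\ell}^2=\frac\ell2\|u\|_{q_\ell}^2 ,
\]
which is \eqref{eq:Sob}.

\emph{The case of equality.} Suppose that $u$ gives equality and $\|u\|_{q_\ell}=1$. Then $u^\sharp$ is a monotone minimizer for $\mu_\ell$. If it depended on $z$, Proposition \ref{prop:key} would give $\theta_{\ell+2}<a_\ell$, contrary to \eqref{eq:claim}. So $u^\sharp$ is a positive minimizer for $\kappa_\ell(\frac\ell2)$, and it is constant by Lemma \ref{lem:bochner}. Hence $|u|$ is constant. Since $|\nabla u|=|\nabla|u||$ almost everywhere, $u$ is constant.

\emph{The constants are sharp.} The function $u=1$ shows that the coefficient of $\|u\|_2^2$ cannot be lowered. For $u=1+\varepsilon x_3$ we have, as $\varepsilon\to0$,
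\begin{equation}\label{eq:test}
\|u\|_{q_\ell}^2-\|u\|_2^2=\frac{4}{3\ell}\,\varepsilon^2+o(\varepsilon^2),\qquad\|\nabla u\|_2^2=\frac23\,\varepsilon^2 .
\end{equation}
So the coefficient $\frac2\ell$ cannot be lowered either. \qed

\medskip
\section{Yamabe metrics -- Proofs of Theorems \ref{thm:S2S2} and \ref{thm:Einstein}}\label{sec:yam}

\begin{proof}[Proof of Theorem \ref{thm:Einstein}]
The scalar curvature of $h_t$ is $2+t\ell$, and its normalized measure does not depend on $t$. For $u\in H^1(\Sp^2\times X)$, let $D_1$ and $D_2$ be the Dirichlet integrals of $u$ along $\Sp^2$ and along $(X,h)$. Then \eqref{eq:yam} for $h_t$ reads
\begin{equation}\label{eq:At}
\|u\|_{q_\ell}^2\leq A_t(D_1+tD_2)+\|u\|_2^2,\qquad A_t=\frac{4(\ell+1)}{\ell(2+t\ell)} .
\end{equation}
If $t>2$, then $A_t<\frac2\ell$, and \eqref{eq:At} fails by \eqref{eq:test}.

If $t=2$, then $A_2=\frac2\ell$ and $(X,\frac12h)$ has Ricci curvature $2$. So \eqref{eq:At} holds by Theorem \ref{thm:Sob}, with equality only for constants. If $t=1$, the metric is Einstein and $\Sp^2\times X$ is not a sphere, so the same conclusion follows from Obata's theorem.

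Let $1<t<2$. All the points $(A_t,tA_t)$ lie on one line, because $2A_t+\ell\,tA_t=\frac{4(\ell+1)}{\ell}$. Moreover $A_2<A_t<A_1$. Hence \eqref{eq:At} is a convex combination, with positive weights, of the inequalities for $t=1$ and $t=2$. It therefore holds, again with equality only for constants.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:S2S2}]
For $t\geq1$, apply Theorem \ref{thm:Einstein} with $X=\Sp^2$. Exchanging the two factors turns $h_t$ into a constant multiple of $h_{1/t}$, which covers $t\leq1$. Finally, $h_t$ has scalar curvature $2(1+t)$ and volume $16\pi^2/t$, so $\mathcal{E}(h_t)=8\pi(1+t)/\sqrt t$.
\end{proof}

\end{document}
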